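\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}

\newcommand\E{\mathbb E}
\renewcommand\Pr{\mathbb P}
\newcommand\eps{\varepsilon}
\newcommand\ka{\kappa}
\newcommand\dcn{d_{\mathrm{cn}}}
\newcommand\dist{\operatorname{dist}}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cU{\mathcal U}
\newcommand\cY{\mathcal Y}
\newcommand\va{\mathbf a}
\newcommand\ve{\mathbf e}
\newcommand\vu{\mathbf u}
\newcommand\vv{\mathbf v}
\newcommand\vw{\mathbf w}
\newcommand\vz{\mathbf z}

\begin{document}
\title{Local--global statistics determine a sparse random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For dense graphs, statistical similarity is equivalent to closeness in the cut metric. We prove a counterpart for random graphs with $\Theta(n)$ edges. Take any two random graphs whose relative entropy with respect to $G(n,c/n)$, or to a clique model of Bollob\'as, Janson and Riordan, is $O(n)$. We show that they are close in the local--global metric if and only if they can be coupled so as to become isomorphic after $o(n)$ edge changes. Moreover, outside a superexponentially unlikely family of graphs, every Lipschitz graph parameter is determined by local--global statistics. The entropy condition is best possible. The key step is to show that, in all but very few graphs, the existence of one colouring with suitable local statistics certifies the number of colourings of a given kind.
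\end{abstract}

\section{Introduction and results}

Bollob\'as, Janson and Riordan~\cite{BJR} constructed a general model of sparse random graphs with dependent edges, and ended by asking how such models fit into a theory of graph limits. Their point of comparison was the dense case. There, Borgs, Chayes, Lov\'asz, S\'os and Vesztergombi~\cite{BCLSV} proved that two graphs have similar subgraph counts, or similar vertex partitions, exactly when they are close in the cut metric. In particular, these statistics decide whether two random models are the same.

With $\Theta(n)$ edges, local statistics are too weak for this purpose: they do not separate $G(n,c/n)$ from a random bipartite graph. Bollob\'as and Riordan~\cite{BR} introduced a finer metric, which records the local statistics of all vertex colourings. Following Hatami, Lov\'asz and Szegedy~\cite{HLS}, it is called the local--global metric. It was also shown in~\cite{BR} that in this range the cut metric reduces to the edit distance, and that for $c>1$ two independent copies of $G(n,c/n)$ are at edit distance $\Omega(n)$.

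Statistics therefore cannot determine an individual sparse graph. The most one can hope for is that they determine its \emph{distribution}, up to $o(n)$ edge changes. We prove this for every random graph whose relative entropy with respect to a bounded clique model is $O(n)$. No independence between the edges is assumed.

\subsection{Models and metrics}

A \emph{bounded hyperkernel} $\ka$ consists of bounded symmetric measurable functions $\ka_j\ge0$ of $j$ variables from a probability space, for $2\le j\le r$. To form $G(n,\ka)$, give the vertices of $[n]$ independent random types. On each $j$-set place an independent Poisson number of hyperedges with mean $j!\,\ka_j/n^{j-1}$, and replace each hyperedge by a clique, merging multiple edges. This is the Poisson form of the clique model of~\cite{BJR}. If $r=2$ and $\ka_2$ is constant, it is an Erd\H os--R\'enyi graph.

We consider random graphs $G_n$ on $[n]$ whose relative entropy satisfies
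\begin{equation}\label{lin}
 D\bigl(G_n\,\|\,G(n,\ka)\bigr)=O(n).
\end{equation}
For a suitable constant hyperkernel $\ka$, examples include every bounded clique model, such a model conditioned on an arbitrary event of probability $e^{-O(n)}$, random regular graphs of fixed degree, and any Achlioptas process run for $O(n)$ steps.

The \emph{edit distance} $d(G,G')$ between graphs on $n$ vertices is the least number of edge insertions and deletions making them isomorphic. A graph parameter $\phi$ is \emph{Lipschitz} if $|\phi(G)-\phi(G')|\le d(G,G')$.

Each colouring of $V(G)$ with $t$ colours gives a distribution on coloured rooted graphs, that of the ball of radius $R$ about a random vertex. Let $\mathcal P_{t,R}(G)$ be the set of these distributions. The \emph{local--global}, or \emph{coloured neighbourhood}, metric is
\[
 \dcn(G,G')=\sum_{t,R\ge1}2^{-t-R}\,
 d_{\mathrm H}\bigl(\mathcal P_{t,R}(G),\mathcal P_{t,R}(G')\bigr),
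\]
where $d_{\mathrm H}$ is the Hausdorff distance induced by total variation.

\subsection{Main results}

\begin{theorem}\label{th_couple}
Let $\ka$ be a bounded hyperkernel, and let $(G_n)$ and $(G_n')$ both satisfy \eqref{lin}. Then the following are equivalent.
\begin{enumerate}
\item[(i)] $G_n$ and $G_n'$ can be coupled so that $\dcn(G_n,G_n')\to0$ in probability.
\item[(ii)] $G_n$ and $G_n'$ can be coupled so that $\E\,d(G_n,G_n')=o(n)$.
\end{enumerate}
\end{theorem}

The bound $O(n)$ cannot be relaxed at all; see Example~\ref{sharp}. A motivating problem of~\cite{BR} is to decide when different kernels give similar graphs. Taking a constant hyperkernel as the reference in \eqref{lin}, we find that two natural interpretations agree.

\begin{corollary}
For bounded hyperkernels $\ka$ and $\ka'$, the graphs $G(n,\ka)$ and $G(n,\ka')$ can be coupled at expected edit distance $o(n)$ if and only if they can be coupled so that their local--global distance tends to $0$ in probability.
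\end{corollary}

Local--global statistics are designed to capture parameters such as the maximum cut, which optimize a local function of a colouring. The next result says that they capture all other Lipschitz parameters as well.

\begin{theorem}\label{th_param}
Given a bounded hyperkernel $\ka$ and $K,\eps>0$, there are $\delta>0$ and $n_0$ with the following property. For every $n\ge n_0$ and every Lipschitz $\phi$ there is a family $\mathcal E$ with $\Pr(G(n,\ka)\in\mathcal E)\le e^{-Kn}$ such that any $G,G'\notin\mathcal E$ on $[n]$ satisfy
\[
 \dcn(G,G')\le\delta\quad\Longrightarrow\quad|\phi(G)-\phi(G')|\le\eps n.
\]
\end{theorem}

An exceptional family depending on $\phi$ is unavoidable, since $\phi$ may be the distance to one fixed graph. Both theorems follow from a statement about families of graphs.

\begin{theorem}\label{th_fam}
Given a bounded hyperkernel $\ka$ and $K,\eps>0$, there is a $\delta>0$ such that the following holds for all large $n$. Let $\cA$ and $\cA'$ be families of graphs on $[n]$, each containing $G(n,\ka)$ with probability at least $e^{-Kn}$. If $\dcn(G,G')\le\delta$ for all $G\in\cA$ and $G'\in\cA'$, then $d(G,G')\le\eps n$ for some $G\in\cA$ and $G'\in\cA'$.
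\end{theorem}

\subsection{Relationship to earlier work}

Borgs, Chayes, Cohn and Zhao~\cite{BCCZ} extended the dense equivalences to suitable graphs whose average degree tends to infinity. For bounded degrees, Newman and Sohler~\cite{NS} showed that local statistics determine a \emph{hyperfinite} graph up to $o(n)$ edits; supercritical random graphs are not hyperfinite. Several notions of convergence for bounded degree graphs are compared by Borgs, Chayes and Gamarnik~\cite{BCG}. Hirst~\cite{Hirst} coupled the symmetric two-block model with $G(n,c/n)$ at sublinear edit distance, below the threshold studied by Mossel, Neeman and Sly~\cite{MNS}.

We borrow several tools. Lemma~\ref{l_rank} is a discrete form of the random perturbation bound of Hazan and Jaakkola~\cite{HJ}, proved by the method of Li and El Gamal~\cite{LE}. The auxiliary Lemma~\ref{l_approx} is in the spirit of decompositions of Gibbs measures by Eldan and Gross~\cite{EG} and Austin~\cite{Austin}. Its proof uses the pinning argument of~\cite{Mont,CKPZ}, the encoding of neighbourhoods by coloured configuration models as in~\cite{BC}, and a property akin to endogeny~\cite{AB}.

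Section~\ref{sec_pre} fixes notation. In Section~\ref{sec_count} we show that local--global statistics control the \emph{number} of colourings. Sections~\ref{sec_stable} and~\ref{sec_approx} associate a configuration model to a given family of graphs. A double counting argument in Section~\ref{sec_main} combines these two facts to prove the theorems. Section~\ref{sec_end} contains the example showing sharpness, and two questions.

\section{Preliminaries}\label{sec_pre}

Let $Q$ be the law of $G(n,1/n)$. It gives each graph with $m$ edges the probability $q_m=q_0(n-1)^{-m}$. We first prove Theorem~\ref{th_fam} with $Q$ as the reference measure. We shall use the standard inequality
\begin{equation}\label{ent}
 \mu(E)\log(1/\nu(E))\le D(\mu\|\nu)+\log2.
\end{equation}

Fix $K$. In $G(n,\ka)$, the number of hyperedges meeting a given set of $\beta n$ vertices is dominated by a Poisson variable with mean $O(\beta n)$. By a union bound, there are positive constants $C,\beta_1,\beta_2,\dots$ such that the following holds with probability at least $1-e^{-(K+2)n}$, both in $G(n,\ka)$ and under $Q$. The graph has at most $Cn$ edges and, for every $j$, any set of at most $\beta_jn$ vertices meets at most $n/j$ edges. Call such graphs \emph{tame}.

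In a tame graph, vertices of large degree meet few edges, and only $o(n)$ vertices lie within a bounded distance of any $o(n)$ vertices. Hence the tame graphs are totally bounded under $\dcn$, and for tame graphs on $[n]$,
\begin{equation}\label{tame}
 d(G,G')=o(n)\ \Longrightarrow\ \dcn(G,G')=o(1)\ \Longrightarrow\ e(G)-e(G')=o(n).
\end{equation}

A \emph{decoration} of $G$ with $L$ colours is a subgraph of maximum degree at most $L$ whose edges are oriented and coloured from $[L]$. Thus each edge of $G$ is in one of $2L+1$ states. The \emph{degree vector} of a vertex lists its in- and out-degree in each colour. The \emph{profile} $p$ of a decoration lists the number $p(x)$ of vertices with each non-zero degree vector $x$; it determines the number $m(p)$ of edges. There are $n^{O(1)}$ profiles, and we compare them in the $\ell^1$ norm. Let $N(G,p,\eta)$ be the number of decorations of $G$ with profile within $\eta n$ of $p$.

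Given degree vectors, the \emph{configuration model} attaches the corresponding stubs to the vertices and, for each colour, matches out-stubs to in-stubs uniformly at random. Let $\mu_p$ be its law when degree vectors with profile $p$ are assigned to the vertices in random order.

\begin{lemma}\label{l_conf}
Fix $L$.
\begin{enumerate}
\item[(i)] The measure $\mu_p$ gives the same mass $1/w(p)$ to every decoration of $K_n$ with profile $p$, and $\log(w(p)q_{m(p)})=n\Psi(p/n)+o(n)$ uniformly in $p$, for a uniformly continuous function $\Psi$.
\item[(ii)] Let $\phi$ be Lipschitz, and evaluate it on the underlying simple graph. Then $\mu_p(|\phi-\mu_p\phi|\ge t)\le2e^{-t^2/(32m(p))}$, and $|\mu_p\phi-\mu_{p'}\phi|=O(L\|p-p'\|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $m_c$ count the edges of colour $c$, let $p(0)$ count the isolated vertices, and write $x!$ for the product of the factorials of the entries of $x$. Then
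\[
 w(p)=\frac{n!\prod_cm_c!}{\prod_xp(x)!\,(x!)^{p(x)}},
\]
and (i) follows from Stirling's formula. A switching changes at most four edges, so the first part of (ii) is Azuma's inequality. For the second, one can pass from $p$ to $p'$ by $O(L\|p-p'\|)$ operations, each moving a stub or adding or removing a pair of stubs. Under the natural coupling each operation changes $O(1)$ edges.
\end{proof}

\section{Counting colourings}\label{sec_count}

The metric $\dcn$ only sees whether colourings exist. The following lemma, which is the key step, shows that it usually sees how many there are.

\begin{lemma}\label{l_count}
Given $K$, $L$ and $\eta>0$, there is a $\delta>0$ such that for all large $n$ there is a family $\cB$ with $Q(\cB)\le e^{-(K+2)n}$ and the following property. If $G$ and $G'$ are tame, $G'\notin\cB$ and $\dcn(G,G')\le\delta$, then for every $p$,
\[
 N(G',p,\eta)\ge e^{-\eta n}N(G,p,0).
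\]
\end{lemma}

The idea is that a graph with many decorations can store much information in them. We store the same information at the two ends of each of a few edges. In a graph with too few decorations, so many agreements would be an extremely unlikely coincidence. The next lemma measures how much can be stored.

\begin{lemma}\label{l_rank}
Let $A$ be a finite set and $\cU$ the set of bijections $A\to[|A|]$. There is a function $\pi:\cU\times A\to\mathbb R$ such that, if $U,U_1,\dots,U_b$ are independent and uniform on $\cU$, then $\E e^{\pi(U,y)}=1$ for every $y\in A$, and every non-empty $\cY\subseteq A^b$ satisfies
\[
 \E\max_{y\in\cY}\sum_{i=1}^b\pi(U_i,y_i)\ge\log|\cY|-b\log(2+2\log|A|).
\]
\end{lemma}
\begin{proof}
Put $\pi(U,y)=\log\bigl(|A|/(hU(y))\bigr)$, where $h=\sum_{j\le|A|}1/j\le1+\log|A|$. Then $\E e^{\pi(U,y)}=1$.

Generate $U$ by ranking independent standard exponential variables $(E_y)_{y\in A}$ in increasing order. Given a distribution $\nu$ on $A$, let $Y$ minimize $E_y/\nu(y)$. Then $Y$ has law $\nu$, and $\E(E_y\mid Y=y)=\nu(y)$. Given $Y=y$ and $E_y=t$, each other $E_z$ is below $t$ with probability at most $t$. Hence $\E(U(y)\mid Y=y)\le1+|A|\nu(y)$. Two applications of Jensen's inequality give
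\[
 \E\pi(U,Y)\ge-\sum_y\nu(y)\log\bigl(\nu(y)+1/|A|\bigr)-\log h\ge H(\nu)-\log(2h).
\]
Use this to sample a uniform element of $\cY$ one coordinate at a time. The conditional entropies add up to $\log|\cY|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_count}]
Let $\theta>0$ be small compared with $\eta$. Implicit constants multiplying $\theta$ will depend only on $L$. Choose $\Delta\ge2$ so that in a tame graph $G$ at most $\theta n$ edges meet vertices of degree above $\Delta$, and let $G_\Delta$ be $G$ without these edges. Let $A$ be the set of lists of $\Delta^2s$ edge states, where $s$ is so large that $\log(2+2\log|A|)\le\theta s$. Take $\cU$ and $\pi$ from Lemma~\ref{l_rank}, and choose $s'\ge s$ with $\log|\cU|\le\theta s'$. Finally, let $k\ge\Delta s'$ be a large integer.

\emph{Certificates.}
A \emph{layout} in a graph $H$ is a collection of disjoint subtrees, called \emph{blocks}. Each block $B$ has at most $\Delta s$ vertices, all of degree at most $\Delta$ in $H$. It comes with a \emph{shift} $j(B)\in[\Delta s']$ and a list of edges of $H$ meeting $B$, the lists being disjoint. Any $H$ has at most $C_1^n$ layouts, where $C_1$ does not depend on $k$. A decoration $y$ \emph{of the layout} is one using only listed edges. It is determined by its letters $y_B\in A$, padded with absent edges.

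A \emph{certificate} for a profile $p$ in $G$ consists of a set $S$ of edges, a layout in $G-S$, a \emph{tag} $t(B)=(t_i(B))_{i\in\mathbb Z_k}\in\cU^k$ for each block, and decorations $y^1,\dots,y^k$ of the layout with profiles within $\theta n$ of $p$. We require that
\begin{enumerate}
\item[(a)] each edge of $S$ joins two blocks with the same tag, and
\item[(b)] the blocks with any given tag contain at most $3n/|\cU|^k$ vertices.
\end{enumerate}
If there are $b$ blocks, the \emph{value} of the certificate is
\[
 \frac1k\sum_{i}\sum_B\pi\bigl(t_{i+j(B)}(B),y^i_B\bigr)-(b-|S|)\log|\cU|.
\]
Let $M$ be the number of decorations of the layout with profile within $\theta n$ of $p$. The certificate is \emph{false} if its value is at least $\log M+\theta n$. Let $\cB$ consist of the graphs having a false certificate.

\emph{False certificates are rare.}
Fix $H=G-S$, the layout, $p$ and $m=|S|$. For independent uniform tags,
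\[
 \E\sum_{y^1,\dots,y^k}\exp\Bigl(\sum_{i,B}\pi\bigl(t_{i+j(B)}(B),y^i_B\bigr)\Bigr)=M^k.
\]
By Markov's inequality, at most $|\cU|^{km}e^{-k\theta n}$ of the $|\cU|^{kb}$ assignments of tags can occur in a false certificate. For each one satisfying (b), at most $(3n^2/|\cU|^k)^m/m!$ sets $S$ satisfy (a). Since $Q(H+S)=Q(H)(n-1)^{-m}$, summing over all choices gives
\[
 Q(\cB)\le n^{O(1)}C_1^n\,e^{4n-k\theta n}\le e^{-(K+2)n}
\]
once $k$ is large enough.

\emph{Every tame graph has a good certificate.}
Call a component of $G_\Delta$ \emph{large} if it has at least $s'$ vertices, and \emph{small} otherwise. A tree with maximum degree at most $\Delta$ and more than $\Delta s$ vertices has an edge with at least $s$ vertices on each side. So we can cut spanning trees of the large components into \emph{clusters} with between $s'$ and $\Delta s'$ vertices, and cut each cluster into blocks with between $s$ and $\Delta s$ vertices. Let $S$ be the set of edges cut at the second stage. Then $|S|\le b\le n/s\le\theta n$, while $b-|S|\le n/s'$ is the number of clusters. Distribute the other edges of the large components among the lists, and give the blocks of each cluster distinct shifts.

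Consider the decorations of $G$ with profile $p$. Drop their edges in $S$ or outside $G_\Delta$, and classify them by their profiles on the small and the large components. We obtain $p_1$ and $p_2$ with $\|p_1+p_2-p\|=O(\theta n)$ and
\[
 N_1N_2\ge e^{-O(\theta n)}N(G,p,0).
\]
Here $N_1$ counts the decorations of the small components with profile $p_1$, and $N_2$ those of the layout with profile $p_2$.

Give each \emph{cluster} an independent uniform tag, shared by its blocks. Then (a) holds, and with probability $1-o(1)$ so does (b), with $2$ in place of $3$. For each fixed $i$, the rankings $t_{i+j(B)}(B)$ are independent, because the shifts within a cluster are distinct. Apply Lemma~\ref{l_rank} for each $i$ separately. As the value is always $O(n)$, we obtain a certificate of value at least $\log N_2-3\theta n$ that satisfies this stronger form of (b), and in which every $y^i$ has profile exactly $p_2$.

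\emph{Transfer to $G'$.}
The certificate can be written into a vertex colouring with a bounded number of colours. Indeed, give the vertices names from a bounded set so that vertices within distance $3\Delta s'$ in $G_\Delta$ have different names, and let each vertex record its whole cluster and the attached data in terms of these names.

If $\delta$ is small, $G'$ has a colouring with nearly the same statistics in balls of radius $3\Delta s'$. At each vertex of $G'$ whose coloured ball occurs in $G$, we can read off its cluster, if any, with the attached data. Discard the clusters that contain, or are adjacent in $G'_\Delta$ to, any other vertex. This loses an arbitrarily small proportion of the vertices. Every quantity in the definition of a certificate is a sum of bounded local contributions. So what remains is a certificate for $p_2$ in $G'$ of value at least $\log N_2-4\theta n$, lying in the large components of $G'_\Delta$.

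Since $G'\notin\cB$, these components have at least $N_2e^{-5\theta n}$ decorations with profile within $\theta n$ of $p_2$. Also, the small components of $G_\Delta$ and $G'_\Delta$ can be paired off isomorphically, apart from at most $\theta n$ edges. Hence those of $G'_\Delta$ have at least $N_1e^{-O(\theta n)}$ decorations with profile within $O(\theta n)$ of $p_1$. Multiplying the two bounds proves the lemma.
\end{proof}

\section{Stable statistics}\label{sec_stable}

In this section and the next we work along a sequence with $n\to\infty$. Limits, the notation $o(\cdot)$, and the phrases `almost all $n$' and `whp' refer to a fixed non-principal ultrafilter. Our aim is the following lemma.

\begin{lemma}\label{l_approx}
Let $\cA=\cA_n$ be isomorphism-closed families of tame graphs with $Q(\cA)\ge e^{-(K+1)n}$, and let $\alpha>0$. There is an $L$ such that for almost all $n$ some profile $p$ with $L$ colours has the following property. With $\mu_p$-probability at least $e^{-\alpha n}$, the outcome is a decoration of a member of $\cA$ omitting at most $\alpha n$ of its edges.
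\end{lemma}

In the proof, graphs are directed and may have loops and distinguishable parallel edges. Let $\Pi$ be the law under which the ordered pairs of vertices carry independent Poisson numbers of edges with mean $1/n$. Let $P$ be a law, invariant under relabelling, whose density with respect to $\Pi$ changes by a factor $W_1(G,e)\in[1/b,b]$ when $e$ is added to $G$. Here $b$ is a constant.

Let $G$ have law $P$, give its edges independent uniform times in $[0,1]$, and let $G_t$ consist of the edges with times at most $t$. Put $W_t(G_t,e)=\E(W_1(G,e)\mid G_t)$. If $\ve$ is an independent uniform ordered pair, Mecke's formula gives
\begin{equation}\label{mecke}
 \E\sum_{e\in G_t}\psi(G_t-e,e)=tn\,\E\bigl(W_t(G_t,\ve)\psi(G_t,\ve)\bigr)
\end{equation}
for every $\psi\ge0$. The bounds on $W_t$ place $G_t$ stochastically between two Poisson graphs with $\Theta(n)$ edges~\cite{GK}. In particular, whp it has $\Theta(n)$ edges and $\Theta(n)$ isolated vertices.

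Fix $0<\sigma<\tau\le1$, and write $X=G_\tau$ and $Y=G_\sigma$. Let $T$ be a fixed forest with $c$ components, and $T(\vv)$ its copy on a tuple $\vv$ of vertices. Iterating \eqref{mecke}, we find that
\begin{equation}\label{cav}
 n^{-c}\,\E\sum_{T(\vv)\subseteq Y}\psi(Y-T(\vv),\vv)\asymp\E\,\psi(Y,\vv).
\end{equation}
On the right, $\vv$ is a uniform tuple of distinct vertices. The implicit constants do not depend on $\psi\ge0$, and the same holds for $X$.

The \emph{$R$-ball} about a tuple $\vu$ now means the set of edges with an end at distance less than $R$ from $\vu$. For random $\vu$ its size is bounded in probability, and whp it is a forest with one root in each component. Its \emph{shape} is its rooted isomorphism type, with which we identify it by a uniformly random isomorphism. Its \emph{outer} vertices are those at distance $R$.

By \eqref{cav}, if we remove a ball of given shape, the joint law of the remaining graph and the vertices of the ball is at most a constant times the law of the original graph with independent uniform vertices. Up to an error $o(1)$, this remains true if two of the roots are the ends of a random edge, which is also removed. We refer to these facts as \emph{domination}.

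\subsection{Stability}

A \emph{statistic} is a uniformly bounded sequence of functions $f(Y,u_1,\dots,u_s)$, invariant under relabelling. Unless otherwise stated, the \emph{roots} $u_i$ are independent uniform vertices. Let $Y^\gamma$ be obtained from $Y$ by deleting edges independently with probability $\gamma$. Call $f$ \emph{stable} if for every $\eps>0$ there are $\gamma>0$ and a statistic $h$ with
\[
 \lim\E|f(Y,\vu)-h(Y^\gamma,\vu)|\le\eps.
\]
Equivalently, $\lim\E\operatorname{Var}(f\mid Y^\gamma,\vu)\to0$ as $\gamma\to0$. Stability is preserved by taking continuous functions of several statistics, and by averaging over a root. A \emph{label} is a stable statistic with values in a fixed finite set. Rounding a stable statistic, at thresholds that are not atoms of its limiting law, gives a label.

\begin{lemma}\label{l_stab}
\textup{(i)} For any statistic $h$ and $\gamma>0$, the statistic $\E(h(Y^\gamma,\vu)\mid Y,\vu)$ is stable.

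\textup{(ii)} If $f$ is stable, $T$ is a fixed forest, and $\vv$ is uniform and independent of $(Y,\vu)$, then $f(Y+T(\vv),\vu)-f(Y,\vu)\to0$ in probability.
\end{lemma}
\begin{proof}
For (i), write the deleted set as a union of $k$ independent random sets of the same smaller density $\gamma'$. Given $Y$ and $\vu$, the centred conditional expectations of $h$ given the individual sets are orthogonal projections onto orthogonal subspaces. So each has variance $O(1/k)$. The conditional expectation given the first set is a function of $Y^{\gamma'}$ and $\vu$, as required.

For (ii), suppress $\vu$, and take $h$ and $\gamma$ from the definition of stability, with $|h|\le\sup|f|$. Write $\E'=n^{-c}\,\E\sum_B$, where $B$ runs over the copies of $T$ in $Y$. By \eqref{cav}, it suffices to prove that $\E'|f(Y)-f(Y-B)|=o(1)$. Again by \eqref{cav}, $\E'|f(Y-B)-h((Y-B)^\gamma)|=O(\eps)$.

Now $(Y-B)^\gamma$ is $Y^\gamma$ conditioned on the deletion of $B$, so
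\[
 \E'|f(Y)-h((Y-B)^\gamma)|=\E\bigl(|f(Y)-h(Y^\gamma)|\,Z\bigr),
\]
where $Z$ is $\gamma^{-e(T)}n^{-c}$ times the number of wholly deleted copies. The expected number of pairs of copies is $O(n^{2c})$, and that of pairs sharing an edge is $O(n^{2c-1})$. Hence $\E(Z\mid Y)$ is bounded in $L^2$ independently of $\gamma$, and $\E\operatorname{Var}(Z\mid Y)=o(1)$. The last display is therefore $O(\sqrt\eps)+o(1)$. Let $\eps\to0$.
\end{proof}

\begin{lemma}\label{l_level}
Let $f(Y,\vu,\vz)$ be stable and let $\eps>0$. There is a $k$ such that for every $\eta>0$ there are $R$ and stable statistics $g_T$ and $h_{T,S}$, bounded by $\sup|f|$, with the following property. Let $B$ be the $R$-ball about $\vu$ in $Y$, with shape $T$ and outer vertices $\vw$. Let $S$ contain each outer vertex independently with probability $1/k$. Then
\begin{align*}
 \lim\E|f(Y,\vu,\vz)-g_T(Y-B,\vw,\vz)|&\le\eps,\\
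 \lim\E|g_T(Y-B,\vw,\vz)-h_{T,S}(Y-B,\vw_{S^c},\vz)|&\le\eta.
\end{align*}
\end{lemma}
\begin{proof}
Flag each edge of $Y$ independently with probability $\gamma=1/k$. Let $Y^{(R)}$ be $Y$ without the flagged edges outside the $R$-ball. Let $f_R$ be the conditional expectation of $f$ given the roots, $Y^{(R)}$, and the flags inside the ball. These flags carry no information about $Y$, so $f_R$ is a statistic evaluated at $Y^{(R)}$.

The sequence $(f_R)$ is a bounded martingale. Choose $k$ so that $\lim\|f-f_0\|_2\le\eps$, and then $R\ge1$ so that $\lim\|f_R-f_{R-1}\|_2\le\eta$. Let $S$ consist of the outer vertices whose edge in $B$ is flagged. Average $f_R$ and $f_{R-1}$ over the flags outside $B$ to obtain $g_T$ and $h_{T,S}$. Jensen's inequality gives both bounds.

The averages have the stated form. Indeed, they are computed by thinning $Y-B$ and attaching $T$, or $T$ without the leaves in $S$, at the given outer vertices. By invariance, any isolated vertices can serve as the other vertices of $T$; set the value to $0$ if there are too few. Stability follows from Lemma~\ref{l_stab}(i).
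\end{proof}

We shall use this lemma twice in the following way. Divide the outer vertices at random into $k$ groups, each distributed as $S$. Change the input of $g_T$ one group at a time, so that every intermediate input has the original law and is independent of the groups. The change in a group $S$ does not affect $h_{T,S}$, so altogether $g_T$ changes by at most $2k\eta$ in $L^1$. Call this a \emph{sweep}.

\subsection{Vertex labels}

We show next that a stable statistic depends on each root through a bounded amount of information.

\begin{lemma}\label{l_label}
Let $f(Y,u_1,\dots,u_s)$ be stable and let $\eps>0$. There are labels $\ell(Y,u,\va)$ and $\xi(Y,\va)$, where $\va$ is a tuple of further roots, such that in the limit $f$ is within $\eps$ in $L^1$ of a function of $\xi(Y,\va)$ and the $\ell(Y,u_i,\va)$.
\end{lemma}
\begin{proof}
We may assume that $|f|\le1$ and $s\ge1$, and it suffices to achieve an error $O(\eps)$. Write the roots as $(u,\vz)$, and let $\|\cdot\|$ denote the mean absolute value over $\vz$. Apply Lemma~\ref{l_level} to the ball about $u$, with $2k\eta=\eps^3$. Fix a finite set of shapes of total probability at least $1-\eps$. Put $g(Y,u,\vz)=g_T(Y-B,\vw,\vz)$ for these shapes, and $g=0$ otherwise. Then $\lim\E|f-g|=O(\eps)$. Also $g$ is stable, by domination and because $B$ is likely to survive a light thinning. Define
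\[
 \rho(u,u')=\|g(Y,u,\cdot)-g(Y,u',\cdot)\|.
\]
We claim that there is a $c>0$ such that, with limiting probability $1-O(\eps)$, at least $cn$ vertices $u'$ have $\rho(u,u')\le3\eps$.

Condition on $T$ and $Y-B$, assuming that $Y-B$ has $\Theta(n)$ isolated vertices. By \eqref{mecke}, the law of $\vw$ is within constant factors of the uniform law on tuples of distinct vertices. Perform a sweep, resampling each group from its conditional law given the others. The result $\vw'$ has bounded conditional density given $\vw$, and the expected norm of the change in $g_T$ is at most $\eps^3+o(1)$. By Markov's inequality, there is a $c_1>0$ such that, with limiting probability $1-O(\eps)$, the shape lies in our finite set and a proportion at least $c_1$ of all tuples $\vw'$ satisfy
\begin{equation}\label{good}
 \|g_T(Y-B,\vw,\cdot)-g_T(Y-B,\vw',\cdot)\|\le\eps.
\end{equation}
In this case call $(Y,u)$ \emph{good}.

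Let $\chi:\mathbb R\to[0,1]$ be continuous, equal to $1$ up to $2\eps$ and to $0$ from $3\eps$ on. Let $v(Y,u)$ be the average of $\chi(\rho(u,u'))$ over $u'$; this is stable. Fix a shape $T$ in our set, and add to $Y$ a copy of $T$ on uniform vertices, with root $u'$ and outer vertices $\vw'$. With conditional probability whp bounded away from zero, its other vertices were isolated. In that case the new value of $g$ at $u'$ is $g_T(Y,\vw',\cdot)$.

By Lemma~\ref{l_stab}(ii), the addition changes $v(Y,u)$ and $g(Y,u,\cdot)$ by $o(1)$ in probability. With domination, the same lemma shows that $g_T(Y,\vw',\cdot)$ and $g_T(Y-B,\vw',\cdot)$ differ by $o(1)$ in probability. So \eqref{good} and the lower bound in \eqref{cav} give
\[
 2c\ge\E\bigl(\mathbf 1_{v(Y,u)\le2c}\,\chi(\rho(u,u'))\bigr)
 \ge c_2\,\Pr(\text{good, shape $T$, }v\le c)-o(1),
\]
where $c_2>0$ does not depend on $c$. Taking $c$ small proves the claim.

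Now let $\va$ be a long tuple of roots. Label $u$ by the index of the first $a_i$ with $\rho(u,a_i)\le\eps'$, or by $0$ if there is none. Here $\eps'\in(3\eps,4\eps)$ is not an atom of the limiting law of $\rho$. By the claim, the label $0$ has probability $O(\eps)$, while every other class has $\rho$-diameter at most $8\eps$. Averaging over the class of $u$ thus changes $g$, and hence $f$, by $O(\eps)$ in $L^1$.

Do this for each root, and let $\ell$ record all the resulting labels. Since averaging is a contraction, $f$ is within $O(s\eps)$ of its averages over products of classes. The class proportions, and the integrals of $f$ over these products, are stable statistics of $(Y,\va)$. Let $\xi$ record them with sufficient precision.
\end{proof}

The last lemma of this section computes labels of one random subgraph of $X$ locally from labels of another.

\begin{lemma}\label{l_trans}
Let $f$ be a label with at least two roots, and let $\eps>0$. There are $R$ and labels $\ell(Y,w,\va)$ and $\xi(Y,\va)$ with the following property. Let $Y'$ be a conditionally independent copy of $Y$ given $X$, $\va$ and $\xi(Y,\va)$. Let $e$ be a uniform edge of $X$, and let $\vu$ consist of its ends followed by independent uniform vertices. Mark each edge $e'$ of $X$ with whether it lies in $Y'$, and with the values $\ell(Y-e',w,\va)$ at its ends $w$.

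Then, with limiting probability at least $1-\eps$, the value $f(Y'-e,\vu)$ is given by a function of $\xi(Y,\va)$ and the isomorphism type of the marked $R$-ball about $\vu$ in $X-e$.
\end{lemma}
\begin{proof}
Code the values of $f$ as integers. Whatever $\xi$ we choose, $(X,Y',\va)$ has the same law as $(X,Y,\va)$. By domination, the conclusion of Lemma~\ref{l_level} holds for $(Y'-e,\vu)$ too. Take the errors to be $\eps/10$ and $\eta$, with $k\eta$ small compared with $\eps$.

Let $B$ be the $R$-ball in $Y'-e$, and let $B^+$ be the $R$-ball in $X-e$ together with $e$. Ignoring an event of probability $\eta$, we may assume that $B^+$ is a forest with one of finitely many shapes. Every outer vertex of $B$ is then an outer vertex of $B^+$. Apply Lemma~\ref{l_label} to all relevant $g_T$ and $h_{T,S}$, so accurately that the errors after domination are at most $\eta$. Combine the labels into $\ell$ and $\xi_0$.

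For each outer vertex $w$ of $B^+$, put
\[
 x_w=\ell(Y-B^+,w,\va),\qquad x'_w=\ell(Y'-B^+,w,\va).
\]
By Lemma~\ref{l_stab}(ii) and domination, whp these values do not change if we put back any edges of $B^+$ not meeting $w$. Likewise, whp $\xi_0$ is unaffected by the edges of $B^+$. Hence, up to errors $O(\eta)$, the values of $g_T$ and $h_{T,S}$ are functions $\varphi_T(\xi_0,x')$ and $\psi_{T,S}(\xi_0,x'_{S^c})$. Moreover, $x_w$ is whp the mark at $w$ on the edge of $B^+$ ending there. It remains to replace $x'$ by $x$.

Let $z_1,z_2,\dots$ be new uniform vertices, and let $\lambda_i=\ell(Y,z_i,\va)$. Let $H_t$ be the entropy of $\lambda_{t+1}$ given $X$, $\va$, $\xi_0$, all the $z_i$, and $\lambda_1,\dots,\lambda_t$. This sequence is bounded and decreasing. Under the same conditioning, the expected relative entropy of $(\lambda_{t+1},\dots,\lambda_{t+M})$ from the product of its marginals is $\sum_{i<M}(H_t-H_{t+i})$. For any fixed $M$, a suitable $t$ makes this as small as we please.

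Append $z_1,\dots,z_t$ to $\va$, and set $\xi=(\xi_0,\lambda_1,\dots,\lambda_t)$. Write $Z=(X,\va,e,\vu)$. Given $Z$, the set $Y\cap B^+$ is independent of $Y-B^+$, which is a thinning of $X-B^+$. Also $\xi(Y,\va)=\xi(Y-B^+,\va)$ whp. By Pinsker's inequality and domination, we can thus choose $t$ so that, given $Z$ and $\xi$, the joint law of $Y\cap B^+$ and the individual $x_w$ is within expected total variation distance $\eta+o(1)$ of the product of its marginals.

Given $Z$ and $\xi$, the pair $(Y'\cap B^+,x')$ is an independent copy of $(Y\cap B^+,x)$. If their laws were exact products, replacing $x'_w$ by $x_w$ in some of the groups would not alter the law of $(\xi,B,x')$. Hence a sweep from $x'$ to $x$ changes $\varphi_T$ by $O(k\eta)$ in $L^1$, and $f(Y'-e,\vu)$ is within $\eps/2$ in $L^1$ of $\varphi_T(\xi_0,x)$. Average this over the identifications of $B$ with $T$, and round to the nearest integer.
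\end{proof}

\section{Approximation by a configuration model}\label{sec_approx}

To prove Lemma~\ref{l_approx}, we repeatedly delete a thin layer of edges and resample it, preserving the law of the graph. By Lemma~\ref{l_trans}, the rates at which new edges appear can be computed locally. This will force the new edges to be nearly uniformly matched, given their local types.

\begin{proof}[Proof of Lemma~\ref{l_approx}]
Let $a>0$ be small compared with $\alpha$. Let $\dist(G)$ be the number of edge changes needed to turn $G$ into an orientation of a member of $\cA$. Then $\Pi(\dist=0)\ge e^{-n}Q(\cA)$. Let $P$ have density proportional to $b^{-\dist(G)}$, where $\log b=2(K+3)/a$. Under $P$, whp $\dist\le an/2$.

Put $\eps=a/(100b)$, let $M$ be a large integer, and set
\[
 \beta=\eps/(2M),\qquad N=\lceil\beta^{-1}\log(1/\eps)\rceil.
\]
The process $W_t(G_t,\ve)$ is a martingale bounded by $b$. So for some $\tau=(1-\beta)^{2i}$ with $0\le i<M$, its increment from $\tau(1-\beta)^2$ to $\tau$ has limiting mean square at most $b^2/M$. Note that $\tau\ge1-\eps$, and take $\sigma=\tau(1-\beta)$. By Lemma~\ref{l_stab}(i), rounding $\E(W_{\tau(1-\beta)^2}\mid Y,\ve)$ gives a label $V(Y,\ve)\in[1/b,b]$ with
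\begin{equation}\label{rate}
 \lim\E\bigl(W_\tau(X,\ve)-V(Y,\ve)\bigr)^2\le9b^2/M.
\end{equation}

\emph{The process.}
We choose labels backwards in time. Let $\ell_N$ be constant and let $\eps_N=1$. Given $\ell_j$ and $\eps_j$, with $j\ge1$, apply Lemma~\ref{l_trans} to
\begin{multline*}
 f_j(Y,v_1,v_2,z_1,z_2,\va)\\
 =\bigl(\ell_j(Y,v_1,\va),\,\ell_j(Y,v_2,\va),\,\ell_j(Y,z_1,\va),\,V(Y,z_1,z_2)\bigr),
\end{multline*}
with an error small compared with $\eps_j$ and $1/M$. This gives $R_j$, $\ell_{j-1}$ and $\xi_{j-1}$. Then choose $\Delta_j$ sufficiently large, and after it $\eps_{j-1}>0$ sufficiently small.

Let $(X_0,Y_0)$ have the law of $(X,Y)$, and let $\va_0,\dots,\va_N$ be independent tuples of uniform vertices. At step $j=1,\dots,N$, first draw $Y_j\subseteq X_{j-1}$ by deleting edges independently with probability $\beta$, conditioned on
\[
 \xi_{j-1}(Y_j,\va_{j-1})=\xi_{j-1}(Y_{j-1},\va_{j-1}).
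\]
Then draw $X_j=Y_j+L_j$ from the conditional law of $X$ given $Y=Y_j$. List the edges of $L_j$ in random order, and call them \emph{new}. By induction, $(X_j,Y_j)$ has the law of $(X,Y)$, and the history up to step $j$ is independent of $\va_j$.

The conditioning costs expected relative entropy $O(1)$ at each step. By Hoeffding's bound and the variational formula for relative entropy, it changes the expected number of deletions from any previously determined set by $O(\sqrt n)$. So the expected number of edges of $X_0$ surviving to the end is at most $\eps bn+o(n)$. Let $X^*$ consist of the new edges in $X_N$. Since $X_N$ has the law of $G_\tau$, Markov's inequality gives
\begin{equation}\label{near}
 \lim\Pr\bigl(\dist(X^*)\le an\bigr)>9/10.
\end{equation}

\emph{Colours.}
Initially all vertices have the same colour, and each edge $e$ of $X_0$ is coloured by the values $\ell_0(Y_0-e,w,\va_0)$ at its ends. At step $j$, each edge of $X_{j-1}$ first appends to its colour whether it lies in $Y_j$. We then perform $R_j$ rounds of refinement in $X_{j-1}$. In one round, each vertex appends the multiset of directions and colours of its edges, or a special symbol if its degree exceeds $\Delta_j$; then each edge appends the colours of its ends. Finally, each edge of $L_j$ is coloured by $j$ and the colours of its ends. The total number of possible colours is bounded. Write $c_j(u)$ for the colour of $u$ after step $j$.

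We claim that the following hold in the limit.
\begin{enumerate}
\item[(A)] Some function of the edge colours, chosen in terms of $\va_j$ and the history up to step $j$, gives the values $\ell_j(Y_j-e,w,\va_j)$ at both ends of each $e\in X_j$, with at most $\eps_jn$ exceptions in expectation.
\item[(B)] For $j\ge1$ there is a function $\theta_j$ from pairs of colours to the range of $V$, chosen before $L_j$ is drawn, such that $V(Y_j,u,v)=\theta_j(c_j(u),c_j(v))$ with probability at least $1-1/M$ for uniform $u$ and $v$.
\end{enumerate}
For $j=0$, (A) holds by definition. Suppose that it holds for $j-1$, and consider the ball in Lemma~\ref{l_trans} for $f_j$. By the choice of $\Delta_j$, it is very likely to be a forest whose vertices have degrees at most $\Delta_j$. It is then very unlikely to contain an exceptional edge, by the choice of $\eps_{j-1}$. For such a ball, the refined colours of $e$ and the remaining roots determine the marked isomorphism type. Thus, with as small an error as we wish, $f_j(Y_j-e,\vu)$ is a function of these colours, the function depending on the history.

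Use $\va_j$ for the roots $\va$. Fixing the best choice of $z_1,z_2$, we obtain (A) for the edges of $Y_j$. By Lemma~\ref{l_stab}(ii) and domination, whp the removal of $e$ does not affect the last two coordinates of $f_j$. Fixing the best choice of the other roots, we obtain (B), and also a function of $c_j(u)$ giving $\ell_j(Y_j,u,\va_j)$ for nearly all $u$. The expected number of edges of $L_j$ meeting the exceptional vertices is at most $2b$ times their number. This gives (A) for $L_j$, and proves the claim.

\emph{Comparison with a local process.}
Fix the initial data $X_0$, $Y_0$ and $(\va_j)$. For a fixed sequence $\theta=(\theta_j)$, define a process with law $Q_\theta$ as follows. Deletions are independent, colours are computed as above, and $L_j$ is Poisson with mean $\beta\tau\,\theta_j(c_j(u),c_j(v))/n$ on each pair $(u,v)$.

In the true process, given $Y_j$, the layer $L_j$ has Papangelou intensity (the factor appearing in its Mecke formula) equal to $\lambda(e)=\beta\tau W_\tau(X_j,e)/n$. Its relative entropy with respect to a Poisson process with means $\nu(e)$ is therefore at most
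\[
 \E\sum_e\Bigl(\lambda(e)\log\frac{\lambda(e)}{\nu(e)}-\lambda(e)+\nu(e)\Bigr)
 \le\E\sum_e\frac{(\lambda(e)-\nu(e))^2}{\nu(e)}.
\]
The first bound is Wu's inequality~\cite{Wu}. To see it directly, reveal the edges at independent uniform times. The arrival rates are conditional expectations of $\lambda$, and Jensen's inequality applies.

Sum over $j$, using \eqref{rate} and (B). Each deletion step contributes $O(1)$. So does conditioning on the random sequence $\theta$, since it has boundedly many possible values. Hence the law of the history, given the initial data and $\theta$, has expected relative entropy with respect to $Q_\theta$ at most
\begin{equation}\label{kl}
 20b^3N\beta n/M+o(n)\le an/6.
\end{equation}
The last inequality holds for large $M$, because $N\beta\le1+\log(1/\eps)$.

The \emph{class} of a new edge consists of its birth step, its deletion step if any, and the final colours of its two ends. Condition further on the deletion steps of the initial edges, on all final vertex colours, on the class of each listed new edge, and on the multisets of tails and of heads in each class.

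Permuting the tails, or the heads, within a class preserves the multiset of classes and directions at every vertex. By induction over the rounds of refinement, it preserves all colours. It therefore preserves the $Q_\theta$-probability of the history. So under $Q_\theta$ the conditional law of $X^*$, coloured by classes, is a configuration model.

By the chain rule, \eqref{kl} also bounds the expected relative entropy after this conditioning. Together with \eqref{near}, it shows that for some value of the conditioning the relative entropy is at most $an/3$, while the true conditional probability that $\dist(X^*)\le an$ is at least $1/2$. By \eqref{ent}, we have found a configuration model with boundedly many colours for which
\[
 \Pr(\dist\le an)\ge e^{-an}.
\]

\emph{Removing the surplus edges.}
This model has at most $(C+1)n$ edges. Take $L$ at least the number of colours, and so large that in a tame graph at most $an$ edges meet vertices of degree above $L$. Deleting at most $2an$ edges turns any outcome with $\dist\le an$ into a decoration of a member of $\cA$ omitting at most $2an$ of its edges.

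If $a$ is small enough, there are at most $e^{\alpha n/2}$ choices for the set of deleted stubs. Hence one choice works with probability at least $e^{-\alpha n}$. Conditioning on these stubs being matched among themselves can only increase this probability, and leaves the configuration model on the remaining stubs. Let $p$ be its profile. As $\cA$ is closed under isomorphism, the lemma follows.
\end{proof}

\section{Proofs of the main results}\label{sec_main}

\subsection{The Erd\H os--R\'enyi case}

\begin{proof}[Proof of Theorem~\ref{th_fam} for the reference measure $Q$]
Suppose that the result fails for some $K$ and $\eps$. Along a sequence with $n\to\infty$, there are then families $\cA$ and $\cA'$ at edit distance more than $\eps n$ from each other, with $\dcn=o(1)$ uniformly on $\cA\times\cA'$. We may assume that they are closed under isomorphism, consist of tame graphs, and have probability at least $e^{-Kn}/2$. We take limits along an ultrafilter as before.

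Let $\cA^\alpha$ be the family of graphs within $\alpha n$ edits of $\cA$, and set
\[
 I(\cA)=\sup_{\alpha>0}\,\lim\,-\frac1n\log Q(\cA^\alpha)\le K.
\]
By symmetry we may assume that $I(\cA')\le I(\cA)=I$. Let $\alpha>0$ be small. We write $\omega$ for various quantities that tend to $0$ with $\alpha$; the rate will not depend on the number $L$ of colours.

Take $L$ and $p$ from Lemma~\ref{l_approx}, and let $m=m(p)\le Cn$. By Lemma~\ref{l_conf}(i), there are at least $e^{-\alpha n}w(p)$ decorations of the kind described there. Their underlying graphs have $m$ edges and lie in $\cA^\alpha$, so there are at most $Q(\cA^\alpha)/q_m$ such graphs. Hence some $G\in\cA$ with $e(G)\le m+\alpha n$ satisfies
\begin{equation}\label{many}
 N(G,p,0)\ge w(p)q_m\,e^{(I-\omega)n}.
\end{equation}

Choose $\eta>0$ small in terms of $\alpha$ and $L$, and take $\delta$ and $\cB$ from Lemma~\ref{l_count}. By \eqref{tame}, there is an $\alpha'\in(0,\alpha)$ such that every tame $G'\in(\cA')^{\alpha'}$ has $\dcn(G,G')\le\delta$ and $e(G')\le m+2\alpha n$. Let $\mathcal G$ consist of those of these graphs that are not in $\cB$. Since $I(\cA')\le I\le K$, we have $Q(\mathcal G)\ge e^{-(I+\alpha)n}$. So Lemma~\ref{l_count} and \eqref{many} give
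\begin{equation}\label{double}
 \sum_{G'\in\mathcal G}Q(G')\,N(G',p,\eta)\ge w(p)q_m\,e^{-\omega n}.
\end{equation}

We now count from the other side. A decoration $F$ contributing to \eqref{double} omits at most $3\alpha n$ edges of $G'$. Its total contribution is therefore at most
\[
 q_{e(F)}\sum_{j\le3\alpha n}\binom{\binom n2}{j}(n-1)^{-j}\le q_{e(F)}\,e^{\omega n}.
\]
There are only $n^{O(1)}$ profiles. So for some $p'$ within $\eta n$ of $p$, the number of contributing decorations with profile $p'$ is at least
\[
 \frac{w(p)q_m}{q_{m(p')}}\,e^{-\omega n}\ge w(p')\,e^{-\omega n},
\]
where we used Lemma~\ref{l_conf}(i) and the choice of $\eta$. All their underlying graphs are within $4\alpha n$ edits of $\cA'$.

Let $\phi$ be the edit distance to $\cA$. We have shown that
\[
 \mu_p(\phi\le\alpha n)\ge e^{-\alpha n}
 \qquad\text{and}\qquad
 \mu_{p'}\bigl(\phi\ge(\eps-4\alpha)n\bigr)\ge e^{-\omega n}.
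\]
Both models have at most $Cn$ edges. So the concentration bound in Lemma~\ref{l_conf}(ii) gives $\mu_p\phi\le\omega n$ and $\mu_{p'}\phi\ge(\eps-\omega)n$. By the same lemma and the choice of $\eta$, these two means differ by at most $\alpha n$. For small $\alpha$ this is a contradiction.
\end{proof}

\subsection{Graphs with clustering}

\begin{proof}[Proof of Theorem~\ref{th_fam} in general]
Take sequences of families $\cA$ and $\cA'$, of probability at least $e^{-Kn}$, with $\dcn=o(1)$ uniformly on $\cA\times\cA'$. We must find a pair at edit distance $o(n)$.

Lift the families to the hypergraphs $H$ used to construct $G(n,\ka)$. We may restrict to hypergraphs that are tame, counting hyperedges in place of edges. By Mecke's formula, the probability that $H$ has $t$ disjoint Berge cycles of length $2$ or $3$ is at most $O(1)^t/t!$. For $t=\lceil n/\sqrt{\log n}\rceil$ this is superexponentially small. So we may also assume that some set of $o(n)$ vertices meets all such cycles. Away from this set, the hyperedges are exactly the maximal cliques of the graph with at least two vertices.

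Let $\widehat H$ be the vertex--hyperedge incidence graph of $H$, with two pendant leaves attached to each original vertex. Pad it with isolated vertices so that it has $n'=C'n$ vertices, where $C'$ is a large integer. Suppose that $H$ has $m$ hyperedges of total size $s$, and let $\sigma$ be the product of the factorials of their multiplicities. Then $H$ has probability at most $e^{O(n)}n^{m-s}/\sigma$.

Keeping the labels of the original vertices, we can label the rest of $\widehat H$ so as to give at least $(2n+m)!/(2^n\sigma)$ different graphs. Each has probability at least $e^{-O(n)}n^{-2n-s}$ in $G(n',1/n')$, and different hypergraphs give different labelled graphs. Hence the two families of incidence graphs have probability at least $e^{-O(n')}$ in $G(n',1/n')$.

Outside $o(n)$ vertices, $\widehat H$ is determined locally by the graph. Apart from the vicinity of vertices of large degree, a colouring of $\widehat H$ can be recorded in a bounded colouring of the graph. So $\dcn=o(1)$ uniformly between the two families of incidence graphs. By the case already proved, they contain graphs $\widehat H$ and $\widehat H'$ at edit distance $o(n)$.

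By tameness, the corresponding bijection preserves all but $o(n)$ of the balls of radius $4$. The original vertices can be recognized as the neighbours of leaves. It follows that $H$ and $H'$ are isomorphic up to $o(n)$ hyperedges, as required.
\end{proof}

\subsection{Parameters and couplings}

\begin{proof}[Proof of Theorem~\ref{th_param}]
Let $3\delta$ be the constant given by Theorem~\ref{th_fam} for $K+1$ and $\eps/3$. On tame graphs, $\phi$ ranges over an interval of length at most $2Cn$. So we can partition the tame graphs into boundedly many cells, each of $\dcn$-diameter at most $\delta$, on each of which $\phi$ varies by at most $\eps n/3$. Let $\mathcal E$ consist of the graphs that are not tame, together with the cells of probability less than $e^{-(K+1)n}$.

If $G,G'\notin\mathcal E$ and $\dcn(G,G')\le\delta$, then Theorem~\ref{th_fam} applies to their cells. These contain graphs at edit distance at most $\eps n/3$, so $|\phi(G)-\phi(G')|\le\eps n$.
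\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_couple}]
By \eqref{lin} and \eqref{ent}, an event of probability at most $e^{-Kn}$ for $G(n,\ka)$ has probability $O(1/K)$ for $G_n$ and $G'_n$. In particular both graphs are tame with probability $1-O(1/K)$. As $K$ is arbitrary, \eqref{tame} shows that (ii) implies (i).

For the converse, note first that $e(G_n)/n$ and $e(G'_n)/n$ are uniformly integrable. Indeed, given $t>0$, choose $c$ so large that $Z=e(G)\mathbf 1_{e(G)>cn}$ satisfies $\E e^{tZ}\le2$ in $G(n,\ka)$. By the variational formula for relative entropy, $\E Z=O(n/t)$ for $G_n$ and $G'_n$.

Now take the coupling in (i), and let $\phi$ be Lipschitz and zero on the empty graph, so that $|\phi(G)|\le e(G)$. By Theorem~\ref{th_param}, $|\phi(G_n)-\phi(G'_n)|\le\eps n$ with probability $1-O(1/K)-o(1)$, uniformly in $\phi$. Since $K$ and $\eps$ are arbitrary, uniform integrability gives
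\[
 \sup_\phi\bigl|\E\phi(G_n)-\E\phi(G'_n)\bigr|=o(n).
\]
By Kantorovich--Rubinstein duality, this is (ii).
\end{proof}

\section{Sharpness and open questions}\label{sec_end}

\begin{example}\label{sharp}
Theorem~\ref{th_couple} fails if $O(n)$ is replaced by any bound growing faster than linearly. Let $J=J(n)\to\infty$ slowly, with $n$ divisible by $2^{J+1}$. For $1\le j\le J$, let $G^{(j)}$ be the disjoint union of $2^j$ independent random cubic graphs of equal size. Counting cubic graphs shows that $D(G^{(j)}\|Q)=O(jn)$.

Cubic graphs are totally bounded under $\dcn$, and hence so are distributions on them. So for some $i<j$ the graphs $G^{(i)}$ and $G^{(j)}$ can be coupled with $\dcn\to0$ in probability. However, with high probability the components of $G^{(i)}$ all have edge expansion bounded away from zero. To obtain $G^{(j)}$, each must be cut into pieces of at most half its size. The edit distance is therefore $\Omega(n)$ under every coupling.
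\end{example}

Bollob\'as and Riordan~\cite{BR} also study the weaker \emph{partition metric}, which records only the numbers of edges between colour classes. Our certificates need more than this, since the shapes of the blocks must be preserved.

\begin{question}
Does Theorem~\ref{th_couple} hold with the partition metric in place of $\dcn$, when the reference graph is $G(n,c/n)$?
\end{question}

Our proof of Lemma~\ref{l_approx} gives no explicit bound on the number of colours.

\begin{question}
How many colours, and what radius, are needed in Theorem~\ref{th_fam}, as functions of $K$ and $\eps$?
\end{question}

\end{document}
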